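# Stable solutions of Δ²u = f(u) are regular up to dimension 12

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hölder estimates, independent of the nonlinearity, for stable solutions of $\Delta^2u=f(u)$ in dimensions $N\le12$, for every nondecreasing $f$. They hold in the interior and up to the boundary of any smooth bounded domain, under Navier or clamped conditions. This solves the fourth-order version of Brezis's problem on extremal solutions in the optimal range of dimensions. We also prove the interior estimate for $(-\Delta)^m$, in the optimal range, for every $m\ge2$.

## 1. Introduction

Throughout, $m\ge2$ and $f\in C^1(\mathbb R)$ is nondecreasing. A solution of $(-\Delta)^mu=f(u)$ in $\Omega\subset\mathbb R^N$ is *stable* if
$$\int f'(u)\phi^2\le\int|\nabla^m\phi|^2\qquad\text{for all }\phi\in C_c^\infty(\Omega).$$
For $m=2$ we consider two boundary conditions:

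- *Navier*: $u=\Delta u=0$ on $\partial\Omega$, with $\mathcal H=H^2\cap H_0^1(\Omega)$;
- *clamped*: $u=\partial_\nu u=0$ on $\partial\Omega$, with $\mathcal H=H_0^2(\Omega)$.

For these problems stability means, as usual, that $\int f'(u)\phi^2\le\int(\Delta\phi)^2$ for all $\phi\in\mathcal H$.

Suppose that
$$f\ge0,\qquad f(0)>0,\qquad f(t)/t\to\infty\ \text{ as }t\to\infty. \tag{1.1}$$
Consider $(-\Delta)^mu=\lambda f(u)$, either with $m=2$ and Navier conditions, or in a ball with $u\in H_0^m$. There are minimal classical solutions $u_\lambda$ for $\lambda$ in a maximal interval $(0,\lambda^*)$. Their increasing limit $u^*$ as $\lambda\uparrow\lambda^*$ is the *extremal solution* (see [AGGM, BG] and §7). The basic question is in which dimensions $u^*$ is bounded for every $f$.

### Previous results

For the Laplacian this is Brezis's problem. Cabré, Figalli, Ros-Oton and Serra [CFRS] solved it: the answer is $N\le9$. Their interior estimate was recently extended to sign-changing $f$ [HZZ], and to $(-\Delta)^s$ with $0<s<1$ and convex $f\ge0$ [X]. For the bilaplacian, the best results known to me are the following.

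- **Clamped ball.** For $f=e^u$, Dávila, Dupaigne, Guerra and Montenegro [DDGM] proved that $u^*$ is bounded if and only if $N\le12$; see also [M]. For general $f$, Warnault [W] reached $N\le9$.
- **Navier conditions, general domains.** For general convex $f$, Cowan, Esposito and Ghoussoub [CEG] reached $N\le5$. The range $N\le12$ was obtained for $e^u$ [DGGW], for powers [HHY], and for convex $f$ such that $ff''/f'^2$ has a limit at infinity [A].
- **Clamped conditions, general domains.** There is no maximum principle. Even for $e^u$, this case is described in [DGGW] as essentially unexplored.

### New results

For $N>2m$ put $a=N/2-m$. The function $u_s=-2m\log|x|$ solves $(-\Delta)^mu_s=\lambda_se^{u_s}$ with $\lambda_s=4^mm!\prod_{j=0}^{m-1}(a+j)$. The best constant in Rellich's inequality $H\int|x|^{-2m}\phi^2\le\int|\nabla^m\phi|^2$ is $H=\prod_{j=0}^{m-1}(a+2j)^2$. So $u_s$ is unstable exactly when
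$$\Lambda_m:=\frac{\lambda_s}H=\prod_{j=0}^{m-1}\frac{4(j+1)(a+j)}{(a+2j)^2}>1. \tag{1.2}$$
Each factor exceeds $1$ for $a<4$ and decreases to $0$ as $a$ grows. Let $N_m$ be the largest dimension in which (1.2) holds. Then $N_2=12$, $N_3=14$ and $N_4=17$.

**Theorem 1.** *Let $N\le N_m$, and let $u\in C^{2m}(\overline B_1)$ be a stable solution of $(-\Delta)^mu=f(u)$ in $B_1$. Then*
$$\|u\|_{C^\alpha(\overline B_{1/2})}\le C\|u\|_{L^1(B_1)},$$
*where $\alpha>0$ and $C$ depend only on $m$. For every $N>N_m$, even the corresponding $L^\infty$ estimate is false.*

**Theorem 2.** *Let $2\le N\le12$ and let $\Omega$ be a smooth bounded domain. Let $u\in C^4(\overline\Omega)$ be a stable solution of $\Delta^2u=f(u)$ with Navier or clamped conditions. Then*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C\|\Delta u\|_{L^2(\Omega)}. \tag{1.3}$$
*For Navier conditions and $f\ge0$, moreover,*
$$\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}. \tag{1.4}$$
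*Here $\alpha>0$ is absolute and $C$ depends only on $\Omega$.*

**Corollary 3.** *Let $f$ satisfy (1.1), let $N\ge2$, and let $\Omega$ be any smooth bounded domain.*

*(a) If $N\le12$, the extremal solution of the Navier problem in $\Omega$ is bounded, hence classical.*

*(b) If $N\le N_m$, the same holds for $(-\Delta)^mu=\lambda f(u)$, $u\in H_0^m(B_1)$.*

*(c) Let $N\le12$ and $\liminf_{t\to\infty}tf'(t)/f(t)>1$, as for $f=e^u$. Then every classical stable solution of the clamped problem $\Delta^2u=\lambda f(u)$ in $\Omega$, with $\lambda>0$, satisfies $\|u\|_{C^\alpha(\overline\Omega)}\le C(\Omega,f)\sqrt\lambda$.*

No convexity of $f$ or $\Omega$ is assumed. Dimension 12 is optimal: for $f=e^u$ in a ball and $N\ge13$, the extremal solution is unbounded ([DDGM] for clamped conditions, [DFG] for Navier conditions). I do not know whether (1.4) holds for clamped conditions.

### Method

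We test stability with $Zu+\phi$. Here $Z=|x|^{-a}x\cdot\nabla$ is the analogue of the weighted dilation field of [CC, CFRS], and $\phi$ is a free corrector. Since $f'\ge0$, the term $\int f'(u)\phi^2$ can be discarded. What remains is a quadratic form in $(u,\phi)$ that does not contain $f$.

With $\phi=0$ this form is indefinite in the critical dimension. After minimizing over $\phi$, it becomes negative definite and controls all derivatives of $u$ of orders $1,\dots,m$, precisely under (1.2). This part of the proof uses no maximum principle, which is why it reaches clamped boundaries. The computation is done on the logarithmic cylinder, which is also used in [X].

We write $A\simeq B$ for $cB\le A\le CB$.

## 2. An inequality without f

Let $L$ be a linear differential operator of order $m$, scalar or tensor valued, with smooth coefficients and $L1=0$. Let $\mathcal H$ be $H_0^m(\Omega)$, or $H^2\cap H_0^1(\Omega)$ with $m=2$. Suppose that $u\in C^{2m}(\overline\Omega)$ and $V=f'(u)\ge0$ satisfy
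$$\int Lu\cdot L\phi=\int f(u)\phi,\qquad \mathcal I(\phi,\phi)\ge0\qquad\text{for all }\phi\in\mathcal H, \tag{2.1}$$
where $\mathcal I(\phi,\psi)=\int (L\phi\cdot L\psi-V\phi\psi)$.

Call a smooth vector field $Z$ *admissible* in either of two cases:

- $Z$ has compact support in $\Omega$;
- $Z$ is tangent to $\partial\Omega$, and $u$ satisfies the boundary conditions defining $\mathcal H$.

Then $Zu\in\mathcal H$, and $Z^*=-Z-\operatorname{div}Z$ maps $\mathcal H\cap C^{m+1}(\overline\Omega)$ into $\mathcal H$. We also use the local version of this setting, in which test functions and vector fields are supported in a given ball.

Define
$$S=[L,Z],\qquad \tilde S=[Z^*,L]=S+[L,\operatorname{div}Z],$$
$$T=Z^*S+\tilde SZ=[S,Z]-(\operatorname{div}Z)S+[L,\operatorname{div}Z]Z.$$
All three operators have order at most $m$, and $S1=T1=0$. Put
$$\mathcal B_{L,Z}(w,\phi)=\int \Big(|Sw|^2+Lw\cdot Tw+2\,Sw\cdot L\phi+2\,Lw\cdot\tilde S\phi+|L\phi|^2\Big).$$

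**Lemma 4.** *For admissible $Z$, we have $\mathcal I(Zu,Zu)=\mathcal B_{L,Z}(u,0)$, and $\mathcal B_{L,Z}(u,\phi)\ge0$ for all $\phi\in\mathcal H$.*

*Proof.* Integration by parts along $Z$ produces no boundary terms. For $\phi\in\mathcal H\cap C^{m+1}$,
$$\int V(Zu)\phi=\int f(u)Z^*\phi=\int Lu\cdot LZ^*\phi,$$
$$\int LZu\cdot L\phi=\int (Su\cdot L\phi+Lu\cdot Z^*L\phi).$$
Subtracting gives $\mathcal I(Zu,\phi)=\int (Su\cdot L\phi+Lu\cdot\tilde S\phi)$. By density this holds for all $\phi\in\mathcal H$.

Take $\phi=Zu$, write $LZu=Su+ZLu$, and integrate by parts along $Z$ again. This gives the first assertion. Consequently
$$\mathcal B_{L,Z}(u,\phi)=\mathcal I(Zu+\phi,Zu+\phi)+\int V\phi^2\ge0.\qquad\square$$

## 3. The model form

In this section and the next, $N=N_m$. There are three model cases.

- **(I)** $D=\mathbb R^N$ and $L_0=\nabla^m$, with no boundary condition.
- **(N)** $m=2$, $D=\{x_{12}>0\}\subset\mathbb R^{12}$ and $L_0=\Delta$, with the condition $w=0$ on $\partial D$.
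- **(C)** The same as (N), with the condition $w=|\nabla w|=0$ on $\partial D$.

Define
$$[w]_A^2=\sum_{j=1}^m\int_{D\cap A}|x|^{2j-N}|\nabla^jw|^2,\qquad \|\phi\|^2=\sum_{j=0}^m\int_D|x|^{2j-2m}|\nabla^j\phi|^2,$$
and $[w]=[w]_{\mathbb R^N}$. Let $\mathcal X$ be the space of $\phi$ with $\|\phi\|<\infty$ that satisfy the boundary condition. Cutting off near the origin shows that such functions are in $H^m$ there as well.

Suppose that $|\nabla^jZ|\le C_j|x|^{1-a-j}$ for all $j$, and take $L=L_0$. Counting homogeneities gives
$$|Sw|+|x|^{-a}|L_0w|+|x|^a|Tw|\le C\sum_{j=1}^m|x|^{j-N/2}|\nabla^jw|,\qquad |x|^a|\tilde S\phi|\le C\sum_{j=0}^m|x|^{j-m}|\nabla^j\phi|.$$
Hence $\mathcal B_{L_0,Z}$ is a bounded quadratic form in the pair $(w,\phi)$:
$$|\mathcal B_{L_0,Z}(w,\phi)|\le C([w]^2+\|\phi\|^2). \tag{3.1}$$

For small $\vartheta>0$, fix a smooth function $\eta_\vartheta$ of $\log|x|/\log\vartheta$ such that
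$$\eta_\vartheta=1\text{ on }B_{\vartheta^{2/3}},\qquad \eta_\vartheta=0\text{ off }B_{\vartheta^{1/3}},\qquad |x|^j|\nabla^j\eta_\vartheta|\le \frac{C_j}{|\log\vartheta|}\quad(j\ge1). \tag{3.2}$$
Let $Z_0=|x|^{-a}x\cdot\nabla$ and $\mathcal B_0=\mathcal B_{L_0,Z_0}$.

**Proposition 5.** *In each model case, let $w\in C^m(\overline D)$ have compact support and satisfy the boundary condition. Then there is $\phi\in\mathcal X$ with*
$$\|\phi\|\le C[w],\qquad \mathcal B_0(w,\phi)\le-c[w]^2,$$
*where $c,C>0$ depend only on $m$.*

### Reduction to a symbol

Since $w$ is bounded, $[\eta_\vartheta w]\to0$ as $\vartheta\to0$. In the boundary cases, extend $w$ and $\phi$ oddly, which doubles every integral. By (3.1) and approximation, we may assume that $w\in C_c^\infty(\mathbb R^N\setminus\{0\})$, with the same parity and boundary condition.

The integrations by parts of Lemma 4 give, for smooth compactly supported $\phi$,
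$$\mathcal B_0(w,\phi)=\int\big([(-\Delta)^m,Z_0]w\big)(Z_0w+2\phi)+\int|L_0\phi|^2 .$$
Write $x=e^t\theta$ with $\theta\in\mathbb S^{N-1}$. Expand $w$ and $e^{at}\phi$ in real orthonormal spherical harmonics, and take Fourier transforms in $t$. Call the coefficients $U$ and $\Phi$. Let $k$ be the degree of the harmonic and $\xi$ the frequency, and put
$$z=i\xi,\qquad \tau=\xi^2.$$

For a spherical harmonic $Y$ of degree $k$,
$$(-\Delta)^m(|x|^zY)=Q\,|x|^{z-2m}Y,\qquad (-\Delta)^m(|x|^{z-a}Y)=P\,|x|^{z-a-2m}Y,$$
where
$$Q=\prod_{j=0}^{m-1}\big((k+a+2j)^2-(a+z)^2\big),\qquad P=\prod_{j=0}^{m-1}\big((k+a+2j)^2+\tau\big).$$
So the commutator has symbol $\mathcal E=zP-(z-2m)Q$. Since $N=2a+2m$, Plancherel's theorem gives
$$\mathcal B_0(w,\phi)=\int\sum\Big(\operatorname{Re}(\bar z\mathcal E)|U|^2+2\operatorname{Re}(\mathcal EU\bar\Phi)+P|\Phi|^2\Big)d\xi. \tag{3.3}$$
As $P\simeq(1+k^2+\tau)^m$, we also have
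$$\|\phi\|^2\simeq\int\sum P|\Phi|^2d\xi,\qquad [w]^2\simeq\int\sum\min(1,k+\tau)P|U|^2d\xi. \tag{3.4}$$
Formula (3.3) extends to $\phi\in\mathcal X$ by continuity. Moreover $\mathcal B_0(w,\phi)\ge c\|\phi\|^2-C[w]^2$, so the first inequality of Proposition 5 follows from the second.

In cases (I) and (N), take $\Phi=-\mathcal EU/P$. This defines a real function $\phi\in\mathcal X$, which is odd if $w$ is odd. Then $\mathcal B_0(w,\phi)=-\int\sum F|U|^2d\xi$, where
$$F=\frac{|\mathcal E|^2}P-\operatorname{Re}(\bar z\mathcal E)=\frac{|\mathcal E|^2}{2P}+\frac P2\left((\tau+4m^2)\frac{|Q|^2}{P^2}-\tau\right). \tag{3.5}$$
The second equality comes from expanding $|(z-2m)Q|^2=|zP-\mathcal E|^2$. These two cases of Proposition 5 now follow from the next lemma.

**Lemma 6.** *Under (1.2), for all integers $k\ge0$ and all $\xi\in\mathbb R$,*
$$(\tau+4m^2)\frac{|Q|^2}{P^2}-\tau\ge c\min(1,k+\tau).$$

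*Proof.* We have $|Q|^2/P^2=\prod_{j=0}^{m-1}g(k+a+2j)$, where
$$g(K)=\frac{(K^2+\tau-a^2)^2+4a^2\tau}{(K^2+\tau)^2},\qquad 1-g(K)=\frac{a^2(2K^2-a^2-2\tau)}{(K^2+\tau)^2}.$$
As a function of $K^2$, $1-g$ increases up to $K^2=a^2+3\tau$ and then decreases. Its maximum is $a^2/(a^2+4\tau)$. Thus
$$g(K)\ge\frac\tau{\tau+a^2/4}. \tag{3.6}$$

*A bound for one factor.* Let $K\ge\kappa>a$ and $\sigma=(1-a^2/\kappa^2)^2$. We claim that
$$g(K)\ge\frac{\tau+\sigma r}{\tau+r}\qquad\text{whenever }r\ge\kappa^2/3. \tag{3.7}$$
The right side is nonincreasing in $r$, so it suffices to prove
$$(\kappa^2+3\tau)(1-g(K))\le(1-\sigma)\kappa^2. \tag{3.8}$$
Put $y=\tau/\kappa^2$. Then
$$1-g(\kappa)\le(1-\sigma)\frac{1-y}{(1+y)^2}\le\frac{1-\sigma}{1+3y},$$
which is (3.8) for $K=\kappa$.

If $3\tau\le\kappa^2-a^2$, then (3.8) follows for all $K\ge\kappa$ by monotonicity. For larger $\tau$, the left side of (3.8) is at most $a^2(\kappa^2+3\tau)/(a^2+4\tau)$. This quantity decreases in $\tau$, and at $3\tau=\kappa^2-a^2$ it equals $(\kappa^2+3\tau)(1-g(\kappa))$. This proves (3.7).

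*Telescoping.* For $1\le j\le m$, let $\Lambda_j$ be the product of the first $j$ factors in (1.2), and put $r_j=4j^2\Lambda_m^2/\Lambda_j^2$. Then
$$r_m=4m^2,\qquad r_1=\frac{a^2}4\Lambda_m^2,\qquad r_j=\Big(1-\frac{a^2}{(a+2j)^2}\Big)^2r_{j+1}.$$
We check that $r_{j+1}\ge(a+2j)^2/3$ for $1\le j<m$. Note that $\Lambda_{j+1}\ge\Lambda_j$ exactly when $a^2\le4(a+j)$.

- Suppose $a^2\le4(a+j)$. Then $\Lambda_{j+1}\le\Lambda_m$, so $r_{j+1}\ge4(j+1)^2$. Also $a\le j+4$, so $(a+2j)^2\le4(j+1)(a+j)\le12(j+1)^2$.
- Suppose $a^2>4(a+j)$. Then $\Lambda_{j+1}\le\Lambda_1=4/a$, so $r_{j+1}\ge a^2(j+1)^2/4$. Also $a>4$, so $a+2j\le\frac34a(j+1)$.

The required bound follows in both cases.

Apply (3.6) to the factor $j=0$. Apply (3.7) to each other factor, with $\kappa=a+2j$ and $r=r_{j+1}$. The product telescopes:
$$(\tau+4m^2)\frac{|Q|^2}{P^2}-\tau\ge\frac{\tau(\tau+r_1)}{\tau+a^2/4}-\tau=(\Lambda_m^2-1)\frac{a^2\tau}{a^2+4\tau}.$$

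Finally, if $k\ge1$, every factor is at least $(1-a^2/(a+1)^2)^2$. The left side is then also at least $c-\tau$. The two bounds together prove the lemma. $\square$

## 4. The clamped half-space

We now prove case (C) of Proposition 5. Here $m=2$, $N=12$ and $a=4$. The difficulty is that the corrector must have zero normal derivative.

Set
$$K=k+5,\qquad \rho=\sqrt{\tau+23},\qquad s=K^2-\rho^2,\qquad h=4\tau^2+68\tau+28.$$
Expanding the symbols gives
$$P=(s+2\tau+22)^2+4\tau,\qquad \mathcal E=4E,\qquad E=s^2+12s-h-8i\xi s. \tag{4.1}$$
Thus $\operatorname{Re}(\bar z\mathcal E)=-32\tau s$ and $F=16W/P$, where
$$W=|E|^2+2\tau sP=s^4+(2\tau+24)s^3+(16\tau+88)s^2+bs+h^2 \tag{4.2}$$
and $b=8\tau^3+88\tau^2-664\tau-672$.

Odd functions contain only degrees $k\ge1$. For these, (4.1), (3.5) and Lemma 6 give
$$|E|+\tau|s|\le CP,\qquad W\simeq P^2. \tag{4.3}$$

### The constraint

The spherical harmonics that are odd in $\theta_{12}$ have the orthogonal basis
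$$p(\theta')\,C^{(\gamma)}_{2j+1}(\theta_{12}),\qquad j\ge0,\quad \gamma=\ell+5.$$
Here $p$ runs through an orthogonal basis of homogeneous harmonic polynomials on $\mathbb R^{11}$, $\ell=\deg p$, and $C_n^{(\gamma)}$ is the Gegenbauer polynomial.

Fix $p$ and $\xi$, and index all quantities by $j$. Then $K_j=\ell+6+2j$. Let $\beta_j$ be the derivative at $0$ of the normalized Gegenbauer polynomial of degree $2j+1$, with signs chosen so that $\beta_j>0$.

An odd $H^2$ function has zero normal derivative on the equator exactly when its coefficients satisfy $\sum_j\beta_jU_j=0$ for every $p$. By the trace theorem, $\sum\beta_j^2/P_j<\infty$.

We use two standard formulas. First, $|(C^{(\gamma)}_{2j+1})'(0)|=2\Gamma(\gamma+j+1)/(\Gamma(\gamma)\,j!)$. Second, the squared norm of $C_n^{(\gamma)}$ is $c_\gamma\Gamma(n+2\gamma)/(n!\,(n+\gamma))$. They give
$$\frac{\beta_{j+1}^2}{\beta_j^2}=\frac{K_j+2}{K_j}\cdot\frac{(2j+3)(2j+2\gamma+2)}{(2j+2)(2j+2\gamma+1)}=\frac{K_j+2}{K_j}\left(1+\frac{2K_j+2}{K_j(K_j+1)-\gamma(\gamma-1)}\right).$$
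This is at least $(K_j+2)^2/K_j^2$. Hence
$$\beta_j^2/K_j^2\ \text{ is nondecreasing in }j. \tag{4.4}$$

Choose
$$\Phi_j=-\frac{4(E_jU_j-\mu\beta_j)}{P_j},\qquad \mu=\frac{\sum\beta_jE_jU_j/P_j}{\sum\beta_j^2/P_j}.$$
Then $\sum\beta_j\Phi_j=0$ and $\sum P_j|\Phi_j|^2\le C\sum P_j|U_j|^2$. So these coefficients define a real function $\phi\in\mathcal X$.

The contribution of $(p,\xi)$ to (3.3) is $-16\mathcal F$, where
$$\mathcal F=\sum2\tau s_j|U_j|^2+R^2,\qquad R^2=\sum\frac{|E_jU_j-\mu\beta_j|^2}{P_j}.$$
It remains to prove that, with an absolute constant $c>0$,
$$\mathcal F\ge c\sum P_j|U_j|^2. \tag{4.5}$$
Completing the square in each $U_j$ gives
$$\mathcal F=\sum\frac{W_j}{P_j}\left|U_j-\frac{\mu\beta_j\bar E_j}{W_j}\right|^2+2\tau|\mu|^2\sum\frac{\beta_j^2s_j}{W_j}. \tag{4.6}$$
Call $j$ *high* if $s_j\ge\rho^2/2$, and *low* otherwise.

### Step 1: the last sum in (4.6) is positive

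We show that
$$\sum_j\frac{\beta_j^2s_j}{W_j}\ge\frac1{10}\sum_{j\text{ high}}\frac{\beta_j^2s_j}{W_j}. \tag{4.7}$$
Since $s_j\ge13-\tau$, this is clear for $\tau\le13$. Let $\tau>13$. Then
$$h\ge4\tau(\tau+17)\ge\tfrac{10}3\tau\rho^2,\qquad \rho^4\le\tfrac56h,\qquad (2\tau+24)\rho^2\le\tfrac65h,\qquad 16\tau+88\le h. \tag{4.8}$$
The two middle statements are equivalent to $14\tau^2+64\tau\ge3034$ and $14\tau^2+58\tau\ge2592$. Also
$$0\le b\rho^2\le8\tau^2(\tau+11)(\tau+23)\le h^2/2.$$

*Negative terms.* Let $13-\tau\le s<0$ and $y=|s|/\rho^2\in(0,1)$. Then
$$(2\tau+24)s^2\rho^2\le2(\tau+12)(\tau-13)^2(\tau+23)\le2\tau^3(\tau+10)\le h^2/8.$$
By (4.2), $W\ge h^2(1-\frac58y)$. Now $K^2|s|=\rho^4y(1-y)$, and $y(1-y)\le\frac25(1-\frac58y)$ for all $y$. Therefore
$$\frac{K^2|s|}W\le\frac25\,\frac{\rho^4}{h^2}. \tag{4.9}$$

*Positive terms.* We claim that
$$\frac{K^2s}W\ge\frac49\,\frac{\rho^4}{h^2}\qquad\text{for }\ \rho^2/2\le s\le4\tau. \tag{4.10}$$
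The function $W/s$ is convex for $s>0$, and $K^2=s+\rho^2$ is affine. So it suffices to check the two endpoints.

At $s=\rho^2/2$ we have $K^2s=\frac34\rho^4$, and the bounds above give
$$W\le\left(\tfrac1{16}+\tfrac18+\tfrac14+\tfrac14+1\right)h^2=\tfrac{27}{16}h^2.$$
At $s=4\tau$,
$$W=432\tau^4+2688\tau^3+3600\tau^2+1120\tau+784\le500\tau^4+2300\tau^3=25\tau^2K^2s.$$
This inequality holds at $\tau=13$, and the difference divided by $\tau^4$ is increasing. By (4.8), $1/(25\tau^2)\ge\frac49\rho^4/h^2$. This proves (4.10).

*Counting.* Let $n$ be the number of indices with $s_j<0$. Since $K_j\ge6+2j$, we have $2n\le\rho-4$.

The range in (4.10) is $\sqrt{3/2}\,\rho\le K\le\sqrt{5\rho^2-92}$. Its length exceeds $2$ at $\rho=6$, and has $\rho$-derivative greater than $\sqrt5-\sqrt{3/2}>1$. So its length exceeds $\rho-4$. If $n\ge1$, this interval lies to the right of $K_0$, and hence contains at least $n$ of the $K_j$.

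Match the negative indices with distinct indices from this interval. By (4.4), (4.9) and (4.10), each negative term has modulus at most $\frac25\big/\frac49=\frac9{10}$ times its partner. This proves (4.7).

### Step 2: low indices

If a low index exists, then $36<\frac32\rho^2$, so $\tau>1$ and $\tau\simeq\rho^2$. For low $j$, put $j'=j+\lceil\rho\rceil$. Then $2\rho\le K_{j'}\le4\rho$, so $j'$ is high.

Since $P_j\ge\rho^4$, (4.3) and (4.4) give
$$\frac{\tau\beta_{j'}^2s_{j'}}{W_{j'}}\ge c\,\frac{\beta_j^2}{P_j}.$$
Both parts of (4.6) are nonnegative. By (4.7), the second part gives $|\mu|^2\sum_{\rm low}\beta_j^2/P_j\le C\mathcal F$. The first part and (4.3) then give
$$\sum_{\rm low}P_j|U_j|^2\le C\mathcal F.$$

### Step 3: all indices

In the definition of $\mathcal F$, the low terms are now bounded in modulus by $C\mathcal F$. For high $j$ we have $2\tau s_j\ge\tau\rho^2$, and for all $j$ we have $P_j\ge\tau\rho^2$. Hence
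$$R^2+\tau\rho^2\sum|U_j|^2\le C\mathcal F. \tag{4.11}$$

With $\nu=K^2-25\ge11$, formula (4.1) gives
$$\operatorname{Re}E=\nu^2+16\nu-2\tau\nu-3\tau^2-84\tau\ge\tfrac12\nu^2-5\tau\rho^2\ge cP-C\tau\rho^2.$$
Since $w$ is clamped, $\sum\beta_jU_j=0$. Therefore
$$\sum(\operatorname{Re}E_j)|U_j|^2=\operatorname{Re}\sum(E_jU_j-\mu\beta_j)\bar U_j\le R\Big(\sum P_j|U_j|^2\Big)^{1/2}.$$
These two inequalities and (4.11) give (4.5). Proposition 5 is proved. $\square$

## 5. Hölder estimates in terms of the energy

In case (I), let $L=L_0$. In cases (N) and (C), let
$$L=\Delta+\sum c_{ij}\partial_{ij}+\sum c_i\partial_i,$$
where the coefficients $c_{ij},c_i$ are smooth and have $C^2(B_1)$ norms at most $\varepsilon$.

**Proposition 7.** *There are $\varepsilon,\alpha,C>0$, depending only on $m$, with the following property. Let $u\in C^{2m}(\overline D\cap\overline B_1)$ satisfy the model boundary condition, and let (2.1) hold for test functions supported in $B_1$. Then*
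$$[u]_{B_r}^2\le Cr^{2\alpha}\sum_{j=1}^m\int_{D\cap B_1}|\nabla^ju|^2\qquad\text{for }0<r\le1.$$

*Proof.* Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{1/2}$, and let $Z=\zeta Z_0$. The homogeneity count behind (3.1) also gives
$$|\mathcal B_{L,Z}(w,\psi)-\mathcal B_{L_0,Z}(w,\psi)|\le C\varepsilon([w]_{B_1}^2+\|\psi\|^2) \tag{5.1}$$
for $\psi$ supported in $B_1$. Only two derivatives of the coefficients of $L$ occur here.

Apply Lemma 4 to the admissible fields $(1-\zeta(x/\delta))Z$. They satisfy the bounds used for (3.1) uniformly in $\delta$, and $[u]_{B_1}<\infty$. By dominated convergence,
$$\mathcal B_{L,Z}(u,\psi)\ge0\qquad\text{for all }\psi\in\mathcal X\text{ supported in }B_1. \tag{5.2}$$

Let $\vartheta$ be small, and put $w=\zeta(x/(2\vartheta))(u-\bar u)$. In case (I), $\bar u$ is the mean of $u$ on $B_{2\vartheta}\setminus B_\vartheta$. In the other cases $\bar u=0$. By Poincaré's inequality,
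$$[u-w]_{B_1}\le CA,\qquad A:=[u]_{B_1\setminus B_\vartheta}.$$

Take $\phi$ from Proposition 5, and set $\psi=\eta_\vartheta\phi$. Near the support of $w$ we have $Z=Z_0$ and $\psi=\phi$. So, by (3.2),
$$\mathcal B_{L_0,Z}(w,\psi)=\mathcal B_0(w,\phi)+\int\big(|L_0\psi|^2-|L_0\phi|^2\big)\le\Big(-c+\frac C{|\log\vartheta|}\Big)[w]^2.$$
Using (5.1), fix $\vartheta$ and $\varepsilon$ so small that $\mathcal B_{L,Z}(w,\psi)\le-\frac c2[w]^2$.

Now (5.2) and the boundedness of the quadratic form give
$$0\le\mathcal B_{L,Z}(u,\psi)\le-\tfrac c2[w]^2+CA(A+[w]).$$
Consequently
$$[u]_{B_\vartheta}^2\le[w]^2\le C_0[u]^2_{B_1\setminus B_\vartheta}.$$
This yields both
$$[u]_{B_1}^2\le C\sum_{j=1}^m\int_{D\cap B_1}|\nabla^ju|^2\qquad\text{and}\qquad [u]_{B_\vartheta}^2\le\frac{C_0}{1+C_0}[u]_{B_1}^2.$$
The seminorm is scale invariant. For $r\le1$, the function $u(r\,\cdot)$ satisfies the same hypotheses, with nonlinearity $r^{2m}f$. Iterating the last inequality proves the proposition. $\square$

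We may assume $\alpha<1$. Return to a stable solution in $\Omega\subset\mathbb R^N$, with $N\le N_m$, and put
$$\mathsf M(x_0,r)=\sum_{j=1}^mr^{2j-N}\int_{\Omega\cap B_r(x_0)}|\nabla^ju|^2.$$
We claim that
$$\mathsf M(x_0,r)\le C(r/R)^{2\alpha}\,\mathsf M(x_0,R)\qquad\text{for }0<r\le R \tag{5.3}$$
in two situations:

- whenever $B_R(x_0)\subset\Omega$;
- in the setting of Theorem 2, whenever $x_0\in\partial\Omega$ and $R\le R_0(\Omega)$.

If $N<N_m$, add variables $y$ on which $u$ does not depend, as in [CFRS]. Interior stability is preserved because $|\nabla^m\phi|\ge|\nabla_x^m\phi|$. For the boundary problems it is preserved because
$$\int|\Delta\phi|^2=\int\big(|\Delta_x\phi|^2+2|\nabla_x\nabla_y\phi|^2+|\Delta_y\phi|^2\big).$$
Estimate (5.3) for the extension implies (5.3) for $u$. So we may assume $N=N_m$.

At interior points, (5.3) is a rescaling of Proposition 7. At a boundary point, translate, rotate and dilate $B_R(x_0)$ to $B_2$. The domain becomes $\{x_N>\chi(x')\}$ locally, with $\|\chi\|_{C^4}\le C_\Omega R$. The map $x\mapsto(x',x_N-\chi(x'))$ preserves volume and the boundary conditions defining $\mathcal H$. For $R\le R_0(\Omega)$, it transforms $\Delta$ into an operator $L$ allowed in Proposition 7. This proves (5.3).

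Morrey's Dirichlet growth theorem now gives, in the setting of Theorem 1,
$$\|u\|_{C^\alpha(\overline B_{1/2})}\le C\|u\|_{H^m(B_1)}. \tag{5.4}$$

In the setting of Theorem 2, write $d(x)=\operatorname{dist}(x,\partial\Omega)$. For $r\ge d(x_0)$, apply (5.3) at a nearest boundary point. For $r<d(x_0)$, first apply the interior estimate with $R=d(x_0)$. We obtain $\mathsf M(x_0,r)\le Cr^{2\alpha}\|u\|_{H^2(\Omega)}^2$ for all $x_0\in\overline\Omega$ and $r\le1$. Since $\|u\|_{H^2}\le C\|\Delta u\|_{L^2}$, Morrey's theorem proves (1.3).

## 6. From the energy to the L¹ norm

Let $G$ denote the Green function, and the Green operator, of either of the following problems:

- $(-\Delta)^m$ on $H_0^m(B_1)$, with $L=\nabla^m$;
- the Navier problem in $\Omega$, with $L=\Delta$.

Put $\omega=G1$. It is smooth up to the boundary, and is comparable to $d^m$ in the first case and to $d$ in the second.

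We use two known estimates. In both cases,
$$G(x,y)\ge c\,\omega(x)\omega(y). \tag{6.1}$$
For the ball this follows from Boggio's formula; see [GGS, Chapter 4]. For the Navier problem it follows from
$$c\,d(x)d(y)\,\Psi(|x-y|+d(x))\le G(x,y)\le C\,d(x)d(y)\,\Psi(|x-y|), \tag{6.2}$$
where $\Psi(r)=r^{2-N}$ for $N\ge3$ and $\Psi(r)=\log(2+1/r)$ for $N=2$. Estimate (6.2) is a direct consequence of the two-sided bounds of Grunau and Sweers [GS]; see also [GGS, Chapter 4]. For $N\ge5$ those bounds read $G\simeq|x-y|^{4-N}\min\{1,d(x)d(y)|x-y|^{-2}\}$.

The next lemma bounds the product of the positive and negative parts of a derivative. This idea comes from the BV estimates of Cinti, Serra and Valdinoci [CSV].

**Lemma 8.** *In either case, let $u$ satisfy (2.1), and let $X$ be an admissible field. Then*
$$\int|X(f(u))|\,\omega\le C_X\|u\|_{H^m}.$$

*Proof.* Put $v=Xu$ and $q=Vv=X(f(u))$. For any $g\in L^2$,
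$$\langle Gg,g\rangle=\sup_{\phi\in\mathcal H}\int(2g\phi-|L\phi|^2).$$
By stability,
$$\langle G|q|,|q|\rangle\le\sup_\phi\int V(2|v|\phi-\phi^2)\le\int Vv^2.$$
The choice $\phi=v$ gives $\langle Gq,q\rangle\ge\int Vv^2-\mathcal I(v,v)$. Subtracting and using Lemma 4, we get
$$4\langle Gq^+,q^-\rangle\le\mathcal I(v,v)\le C\|u\|_{H^m}^2.$$
By (6.1), $(\int q^+\omega)(\int q^-\omega)\le C\|u\|_{H^m}^2$. Also
$$\Big|\int q\omega\Big|=\Big|\int Lu\cdot LX^*\omega\Big|\le C\|u\|_{H^m}.$$
The lemma follows from $(\int|q|\omega)^2=(\int q\omega)^2+4(\int q^+\omega)(\int q^-\omega)$. $\square$

### Proof of the estimate in Theorem 1

After adding variables, we may assume $N=N_m$. Let $M=\|u\|_{H^m(B_1)}$.

Lemma 8 with $X=\zeta\partial_i$ gives $\int_{B_{1/2}}|\nabla(f(u))|\le CM$. Let $\chi=\zeta(2\,\cdot)$, with $\zeta\ge0$. The equation gives $|\int f(u)\chi|\le CM$. By Poincaré's inequality, $\|f(u)\|_{L^1(B_{1/2})}\le CM$.

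Testing the equation with $\chi u$ now gives
$$\int_{B_{1/4}}|\nabla^mu|^2\le CM\big(\|u\|_{H^{m-1}(B_1)}+\|u\|_{L^\infty(B_{1/2})}\big).$$
By (5.4) and interpolation, the bracket is at most $\delta M+C_\delta\|u\|_{L^1(B_1)}$ for every $\delta>0$. Hence, for every $\delta>0$,
$$\|\nabla^mu\|_{L^2(B_{1/4})}\le\delta\|\nabla^mu\|_{L^2(B_1)}+C_\delta\|u\|_{L^1(B_1)}. \tag{6.3}$$

We finish with Simon's absorption argument [S]. Let
$$\Sigma=\sup\big\{r^{m+N/2}\|\nabla^mu\|_{L^2(B_r(y))}:B_{2r}(y)\subset B_1\big\}<\infty.$$
Cover such a ball $B_r(y)$ by a bounded number of balls $B_{r/8}(y_i)$ with $y_i\in B_r(y)$. Apply (6.3), rescaled, in each $B_{r/2}(y_i)$. This gives $\Sigma\le C\delta\Sigma+C_\delta\|u\|_{L^1(B_1)}$, so $\Sigma\le C\|u\|_{L^1(B_1)}$. Estimate (5.4), applied in balls of radius $1/4$ centered in $\overline B_{1/2}$, completes the proof. $\square$

### Proof of (1.4)

Let $M=\|\Delta u\|_{L^2}$ and $g=f(u)\ge0$, so that $u=Gg\ge0$. It suffices to prove
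$$\int_\Omega g\le CM. \tag{6.4}$$
Indeed, (6.4) gives $M^2=\int gu\le CM\|u\|_{L^\infty}$. By (1.3), $\|u\|_{C^\alpha}\le C\|u\|_{L^\infty}$. Interpolating $L^\infty$ between $C^\alpha$ and $L^1$ then gives (1.4).

Use normal coordinates $(p,t)\in\partial\Omega\times(0,t_0)$, where $t=d$ and $t_0$ is small. Apply Lemma 8 to finitely many tangent fields that span the $p$-directions, and test the equation with $\omega$. We obtain
$$\int_{\{d<t_0\}}|\nabla_pg|\,d+\int_\Omega g\,d\le CM. \tag{6.5}$$

Let $\mathcal A_r\varphi(p)$ denote the mean of a function $\varphi$ over the geodesic disc in $\partial\Omega$ with center $p$ and radius $r$. Let $0<t\le r<t_0$ and $x_*=(p,r)$. For every $y\in\Omega$,
$$\mathcal A_r\big[\Psi(|(\cdot,t)-y|)\big](p)\le C\,\Psi(|x_*-y|+r).$$
When $|x_*-y|$ is large compared with $r$, this holds pointwise. Otherwise it follows by integrating $\Psi$ over an $(N-1)$-dimensional disc. By (6.2) and $u=Gg$,
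$$\mathcal A_r[u(\cdot,t)](p)\le C_1\,\frac tr\,u(p,r).$$

Take $r=Jt$, where $J\ge\max(1,2C_1)$. Then $u(\cdot,t)\le u(p,Jt)$ on at least half of the disc. Since $f$ is nondecreasing, $(g(\cdot,t)-g(p,Jt))^+$ vanishes on that half. Poincaré's inequality gives
$$\mathcal A_{Jt}[g(\cdot,t)](p)\le g(p,Jt)+CJt\,\mathcal A_{Jt}\big[|\nabla_pg(\cdot,t)|\big](p).$$
Integrate over $p\in\partial\Omega$ and $0<t<t_0/J$, and use (6.5):
$$\int_{\{d<t_0/J\}}g\le\frac CJ\int_\Omega g+CJM.$$
Here $C$ is independent of $J$. By (6.5), we also have $\int_{\{d\ge t_0/J\}}g\le CJM$. Taking $J$ large proves (6.4), and completes the proof of Theorem 2. $\square$

## 7. Extremal solutions and optimality

### Proof of Corollary 3(a) and (b)

We include the standard preliminary facts, because $f$ is not assumed convex.

*Minimal solutions.* Let $\lambda^*$ be the supremum of the $\lambda$ for which a bounded solution exists. Bounded solutions are classical by elliptic regularity. The map $v\mapsto\lambda Gf(v)$ preserves order. Iterating it from $0$ shows that $\lambda^*>0$, and produces the minimal solutions $u_\lambda$ for $0<\lambda<\lambda^*$. They increase with $\lambda$.

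*Stability.* Suppose that $u=u_\lambda$ is unstable, and put $V=\lambda f'(u)$. Then the compact operator $V^{1/2}GV^{1/2}$ has largest eigenvalue $\mu>1$. Its kernel is nonnegative, so it has a corresponding eigenfunction $e\ge0$.

The function $\varphi=G(V^{1/2}e)$ satisfies $G(V\varphi)=\mu\varphi$. By elliptic regularity and (6.1), $\varphi\simeq\omega$. Since $u\ge\lambda f(0)\omega$, for small $\delta>0$ we have $u-\delta\varphi\ge0$ and
$$\lambda Gf(u-\delta\varphi)\le u-\delta\mu\varphi+o(\delta)\,\omega\le u-\delta\varphi.$$
The iteration from $0$ therefore stays below $u-\delta\varphi$, a contradiction.

*The $L^1$ bound.* Let $\varphi_1\simeq\omega$ be the positive first eigenfunction of the linear problem, with eigenvalue $\mu_1$. Then
$$\lambda\int f(u_\lambda)\varphi_1=\mu_1\int u_\lambda\varphi_1.$$
By (1.1), it follows that $\lambda^*<\infty$ and that $\int f(u_\lambda)\omega$ stays bounded as $\lambda\uparrow\lambda^*$. So $\int u_\lambda=\lambda\int f(u_\lambda)\omega$ stays bounded.

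Part (a) now follows from (1.4).

In part (b), Theorem 1 bounds $u_\lambda(0)$. It remains to see that the radial function $u_\lambda$ is nonincreasing. Regard $w=-u_\lambda'(r)/r$ as a radial function on the unit ball of $\mathbb R^{N+2}$. It belongs to $H_0^{m-1}$, and
$$(-\Delta_{N+2})^{m-1}w=-r^{-1}\partial_r(-\Delta_N)^{m-1}u_\lambda\ge0,$$
because $(-\Delta_N)^{m-1}u_\lambda$ is radial and superharmonic. Positivity of the Green function of the ball gives $w\ge0$. $\square$

### Proof of Corollary 3(c)

There are $\delta,C>0$ such that $t^2f'(t)\ge(1+\delta)tf(t)-C$ for all $t\in\mathbb R$. Test the equation and the stability inequality with $u$:
$$(1+\delta)\int(\Delta u)^2-C\lambda|\Omega|\le\lambda\int f'(u)u^2\le\int(\Delta u)^2.$$
Thus $\|\Delta u\|_{L^2}^2\le C\lambda$, and (1.3) applies. $\square$

### Failure of the estimate in Theorem 1 for N > N_m

Here $\lambda_s\le H$. Write $u_s=p+G(\lambda_se^{u_s})$ in $B_1$, where $p$ is the polyharmonic polynomial with the same Dirichlet data as $u_s$.

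Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The bounded nondecreasing functions
$$f_n(t)=\lambda_s\int_{-\infty}^te^r\chi(r-n)\,dr$$
increase to $\lambda_se^t$. Monotone iteration from $p$ gives smooth solutions $u_n=p+Gf_n(u_n)$ with $p\le u_n\le u_{n+1}\le u_s$. They are bounded in $L^1$. They are stable, since $f_n'(u_n)\le\lambda_s|x|^{-2m}$.

Let $w=u_s-\lim u_n\ge0$. By monotone convergence,
$$w=G\big(\lambda_s|x|^{-2m}(1-e^{-w})\big).$$
Since $|x|^{-m}\in L^2(B_1)$, Rellich's inequality shows that the argument of $G$ belongs to $H^{-m}(B_1)$. Hence $w\in H_0^m(B_1)$, and
$$\lambda_s\int\frac{w^2}{|x|^{2m}}\le\int|\nabla^mw|^2=\lambda_s\int\frac{w(1-e^{-w})}{|x|^{2m}}.$$
This forces $w=0$. So $u_n\uparrow u_s$, and the $u_n$ are not bounded in $L^\infty(B_{1/2})$. $\square$
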